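\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_p}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Dec}{\operatorname{Dec}}

\begin{document}

\title{Division of Spherical and Hyperbolic Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive dimension, the spherical scissors congruence group becomes a rational vector space when we divide out by the classes whose volume and higher Dehn invariants all vanish. The same is true for hyperbolic spaces of odd dimension. We also show that a positive answer to the generalized third problem of Hilbert would imply that the groups themselves are divisible. The only possible obstruction is an explicit family of classes, made from alternate facets of cross-polytopes in $\C^n$.
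\end{abstract}

\maketitle
\tableofcontents

\parskip=4pt
\parindent=0cm

\section*{Introduction}

For $n\ge 2$ let $\hat L_n$ be the scissors congruence group of the sphere $S^{n-1}$, and let $\hat H_n$ be that of hyperbolic space of dimension $n-1$. This paper is about the equation
$$
m\eta=\xi
$$
in these groups, where $\xi$ is the class of a polytope and $m$ is a positive integer.

In Euclidean geometry the equation can always be solved, with the help of dilatations. In the other two geometries it can be solved when $m=2$. In dimension three it can be solved for every $m$, and uniquely, by work of Dupont, Parry, Sah and Suslin \cite{DS,DPS,Su,Du}. The case of $S^4$ reduces to that of $S^3$ \cite{Sah}. These proofs go through $SL_2(\C)$ and the dilogarithm. We know of no published result on division by odd primes in dimension five or more.

Goodwillie \cite{Go} refined the groups $\hat L_n$ to groups $L_n$ that keep track of cones of lower dimension. He constructed a system of higher Dehn invariants $T^{x_0,\dots,x_r}$ on them, and asked whether the system is complete. Let $N_n\subset \hat L_n$ be the subgroup on which the volume and all the higher Dehn invariants vanish. Our main result (Theorem \ref{main}) is that
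$$
\hat L_n/N_n\ \text{ is a rational vector space for every } n\ge 2,
$$
and that the same holds for $\hat H_n$ when $n$ is even. So there is always an $\eta$ such that none of these invariants can tell $m\eta$ from $\xi$. In mixed dimensions the statement is that the group of values of Goodwillie's invariants on $L_n$ is the direct sum of $\Z^2$ and a rational vector space (Theorem \ref{mixed}). We also find that one old problem of the subject implies another: if volume and Dehn invariants determine scissors congruence, as asked in \cite{DS}, then the groups are divisible (Corollary \ref{hilbert}).

This falls short of proving that $\hat L_n$ itself is divisible, and it says nothing about torsion. We can, however, say exactly what stands in the way. Consider a cross-polytope in $\C^n$ on each of whose facets the standard bilinear form is real. Suppose that the form is positive definite on alternate facets. It is then Lorentzian on the others. The definite facets, taken with signs, give a class $R^+$ in $\hat L_n$, and the Lorentzian facets give a class $R^-$ in $\hat H_n$. Theorem \ref{span} says that modulo any odd prime, and modulo suspensions, these classes generate everything.

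The proof has two parts. The first compares real geometry with complex geometry by means of an open piece of the building of $O(n,n)$. The second shows that the mod $p$ homology of the discrete group $O_n(\C)$, twisted by the determinant, vanishes below degree $n$. That statement is a case of the Friedlander--Milnor conjecture \cite{Mi}, and we prove it directly.

Several ideas are borrowed. The comparison of real and complex polytopes in dimension three is due to Dupont, Parry and Sah \cite{DPS}. Our open piece of a building is a relative of the Phan geometries of \cite{DKM}, and our use of small simplices has a precedent in \cite{BBD}. Cathelineau \cite{Ca} proved that the twisted homology of $O_n(\C)$, with $2$ inverted, vanishes below degree $n/2$. The device of using two flags at once is that of Galatius, Kupers and Randal-Williams \cite{GKR}, and we use one of their theorems. Our treatment of the first homology of a double Steinberg module is close to that of Kupers, Rudenko and Sierra \cite{KRS}. Finally, our use of rational function fields imitates the distribution relation of Dupont and Sah \cite{DS} and Suslin's theorem that the Bloch groups of $k$ and $k(u)$ agree.

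The sections are arranged as follows.

\S1 fixes notation and collects standard facts.

\S2 defines $R^+$ and $R^-$ and computes their invariants.

\S3 determines the homology of the positive part of the building. Its top homology is generated by the cross-polytopes of \S2.

\S4 and \S5 prove the vanishing theorem for $O_n(\C)$. They do not depend on \S2 or \S3.

In \S6 the pieces are put together.

\section{Groups and invariants}

The material of this section is standard. We use the notation of \cite{Go}.

\subsection{The groups}

Let $L=\bigoplus L_n$ be the ring of polyhedral cones up to isometry. Let $t$ and $s$ be the elements of $L_1$ given by a point and a line. Then $\hat L=L/tL$ is the spherical scissors congruence ring. Put $\bar L=\hat L/s\hat L$. Measuring angles gives $\hat L_2=\R$ and $\bar L_2=\R/\pi\Z$.

If $x=(x_1,\dots,x_n)$ is a basis of a Euclidean space, write $\langle x\rangle$ for the class of the cone that it generates. Negating one $x_i$ negates this class in $\bar L_n$. Negating all of them is an isometry. Therefore
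\begin{equation}\label{odd}
2\bar L_n=0\quad\text{when $n$ is odd.}
\end{equation}
For $n\ge2$ both $\hat L_n$ and $\hat H_n$ are $2$-divisible \cite[Corollary 2.5]{Du}.

\subsection{Higher Dehn invariants}\label{inv}

There are homomorphisms
$$
\Delta_a:\hat L_n\to\bar L_a\otimes\hat L_{n-a},\qquad \Delta_a:\hat H_n\to\bar L_a\otimes\hat H_{n-a}.
$$
Each takes a simplex $P$ to the sum of $\nu(\sigma,P)\otimes\sigma$ over its faces $\sigma$ of codimension $a$, where $\nu$ denotes the normal cone. In the spherical case the vertex of the cone counts as a face, so that $\Delta_n$ is the projection to $\bar L_n$.

Let $\mathcal U:\hat L\to\R$ be the normalized volume and let $\mathcal W$ be the dual volume. In \cite[\S6.4]{Go} there is a ring map
$$
K=(\mathcal U\otimes1)\star(1\otimes\mathcal W):\bar L\to\R\otimes\R.
$$
It is determined by the equation $K\star(1\otimes \mathcal U)=\mathcal U\otimes 1$, which for a simplex reads
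\begin{equation}\label{K}
\sum_\sigma K(\nu(\sigma,P))\cdot(1\otimes\mathcal U(\sigma))=\mathcal U(P)\otimes1.
\end{equation}
On $\bar L_2$ it records an angle modulo $\pi\Q$. By (\ref{odd}) it vanishes in odd degrees.

\begin{defin}
The \emph{numerical invariants} on $\hat L_n$ are the volume and the maps $(K\otimes T)\circ\Delta_a$, where $a>0$ and $T$ is a numerical invariant on $\hat L_{n-a}$. Their common kernel is $N_n$. The subgroup $N'_n\subset\hat H_n$ is defined in the same way.
\end{defin}

The classical invariants of Dehn and Hadwiger are those in which every $a$ is $2$. The quotients $\hat L_n/N_n$ and $\hat H_n/N'_n$ are torsion-free, since the invariants take values in rational vector spaces. The sum $N=\bigoplus N_n$ is an ideal, since $\sum\Delta_a$, $K$ and $\mathcal U$ are ring maps. The invariant $T^{0,x_1,\dots,x_r}$ of \cite[\S6.5]{Go} is a $\star$-product of scalings of $K$ followed by a scaling of $\mathcal U$, so it vanishes on $N$.

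\subsection{Steinberg modules}\label{st}

We do not distinguish between a poset and its order complex. For a vector space $W$, the poset $\mathcal T(W)$ of proper nonzero subspaces has reduced homology only in degree $\dim W-2$. This homology is $\St(W)$. We put $\St(0)=\Z$. A basis $x$ gives an element $[x]\in \St(W)$. If we set $[x]=0$ for dependent $x$, then $x\mapsto[x]$ kills boundaries in the acyclic complex of all tuples of nonzero vectors.

The poset of proper geodesic subspaces of hyperbolic $(n-1)$-space likewise has reduced homology only in degree $n-2$. Call it $\St(H^{n-1})$. There are isomorphisms
\begin{equation}\label{coinv}
\begin{aligned}
\bar L_n&\cong H_0(O(n);\St(\R^n)\otimes\det),\\
\hat H_n&\cong H_0(\operatorname{Isom}H^{n-1};\St(H^{n-1})\otimes\det).
\end{aligned}
\end{equation}
Each takes a simplex to the symbol of its positively ordered vertices. See \cite[Chapter 3]{Du} or \cite[\S1]{CZ}.

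\subsection{Twisted homology}

Fix an odd prime $p$. All groups are discrete. For a subgroup $G$ of an orthogonal group and a $G$-module, $G$-complex or pair of $G$-complexes $Z$, write $h_*(G;Z)$ for the equivariant homology with coefficients in $\F\otimes\det$. When $Z$ is a point we write $h_*(G)$. In all our complexes the stabilizer of a cell fixes it pointwise.

Call a group \emph{rational} if it is nilpotent and uniquely divisible. An example is the group of points of a unipotent algebraic group in characteristic zero. A rational group has the mod $p$ homology of a point, and it has no nontrivial map to $\{\pm1\}$.

\begin{lemma}\label{compare}
Let $\mathcal A$ and $\mathcal B$ be $G$-posets. Suppose that to each simplex $\sigma$ of $\mathcal A$ we have equivariantly assigned a subposet $\mathcal B(\sigma)$, in such a way that $\mathcal B(\sigma)\subset\mathcal B(\tau)$ when $\tau$ is a face of $\sigma$. Suppose that each stabilizer $G_\sigma$ has a rational normal subgroup $U$ that acts on $\mathcal B(\sigma)$ with rational stabilizers and contractible orbit space. Then the image of $h_*(G;\mathcal A)$ in $h_*(G)$ is contained in the image of $h_*(G;\mathcal B)$.
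\end{lemma}

\begin{proof}
The hypothesis gives $h_*(U;\mathcal B(\sigma))=h_*(U)$, and hence $h_*(G_\sigma;\mathcal B(\sigma))=h_*(G_\sigma)$. So the projection from the double complex $\bigoplus_\sigma C_*(\mathcal B(\sigma))$ to $C_*(\mathcal A)$ induces an isomorphism on $h_*(G;-)$. The same double complex also projects to $C_*(\mathcal B)$, and both projections preserve the augmentation.
\end{proof}

\section{Crosses}

We now construct the classes $R^+$ and $R^-$. Their invariants are computed by flattening a cross-polytope into $\R^n$.

\subsection{Real subspaces of $\C^n$}\label{real}

Give $\C^n$ the bilinear form $\sum x_iy_i$. Its imaginary part $b$ is a real symmetric form of signature $(n,n)$. Call a real subspace of $\C^n$ \emph{positive} if the bilinear form is real and positive definite on it. Call it \emph{Lorentzian} if it has dimension $n$ and the form is real on it with signature $(n-1,1)$. Subspaces of both kinds are isotropic for $b$. A real basis of such a subspace is independent over $\C$, because its Gram matrix is invertible.

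A positive subspace $W$ of dimension $n-1$ lies in exactly two maximal $b$-isotropic subspaces. They are $W\oplus\R u$ and $W\oplus\R iu$, where $u$ is a unit vector orthogonal to $W$. One is positive and the other is Lorentzian.

The maximal $b$-isotropic subspaces transverse to $i\R^n$ are the graphs $\{x+iBx\}$ of real skew-symmetric matrices $B$. Any two graphs meet in even codimension. The positive subspaces of dimension $n$ are the graphs with operator norm $\|B\|<1$. The real linear map
$$
c_\lambda(x+iy)=x+i\lambda y
$$
multiplies both $b$ and $B$ by $\lambda$.

\begin{defin}
A \emph{cross} $\Sigma$ is a system of vectors $v_1,w_1,\dots,v_n,w_n$ in $\C^n$ such that $b(v_i,v_j)=b(w_i,w_j)=0$ for all $i$ and $j$, and $b(v_i,w_j)\ne0$ exactly when $i=j$. For $S\subset\{1,\dots,n\}$, the \emph{facet} $x^S$ is the sequence with $x^S_i=w_i$ for $i\in S$ and $x_i^S=v_i$ for $i\notin S$. A \emph{face} is a subsequence of a facet. The cross is \emph{positive} if $x^S$ spans a positive subspace whenever $|S|$ is even.
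\end{defin}

The odd facets of a positive cross span Lorentzian subspaces. These are not graphs, since they meet the span of $x^\emptyset$ in odd codimension.

If $\Sigma$ is positive, then so is $c_\lambda\Sigma$ for $0<\lambda\le1$. The limit $c_0\Sigma$ is a system of vectors in $\R^n$ whose even facets are bases and whose odd facets are dependent. Call any such system a \emph{flat cross}.

Let $\phi$ be a face of a positive or flat cross, with $n-a$ vertices, $a>0$. Project the $a$ pairs not used by $\phi$ to the orthogonal complement of $\phi$. This changes each vector by a real combination of the vertices of $\phi$, so it does not change $b$. If $\phi$ contains an odd number of the $w_i$, interchange the two members of one remaining pair. The result is a positive or flat cross $\Sigma/\phi$ of dimension $a$.

\subsection{The spherical half}

For a positive or flat cross, $\det x^S$ is real and nonzero when $|S|$ is even. Put
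$$
R^+(\Sigma)=\sum_{|S|\text{ even}}\sgn(\det x^S)\,\langle x^S\rangle\in\hat L_n.
$$
Collecting the facets that contain a given face, we obtain
\begin{equation}\label{dehn+}
\Delta_aR^+(\Sigma)=\sum_{\phi}\pm R^+(\Sigma/\phi)\otimes\langle\phi\rangle
\end{equation}
for $a>0$, where $\phi$ runs through the faces with $n-a$ vertices.

\begin{prop}\label{sph}
Let $\Sigma$ be a positive cross of dimension $n\ge2$. Then $R^+(c_0\Sigma)$ is zero in $\bar L_n$, and $R^+(\Sigma)-R^+(c_0\Sigma)$ belongs to $N_n$.
\end{prop}

\begin{proof}
For a flat cross, $\sum_S(-1)^{|S|}x^S$ is a cycle in the complex of tuples. It therefore gives zero in $\St(\R^n)$. The odd facets contribute nothing, so the first statement follows from (\ref{coinv}).

Next consider a positive cross with $n=2$. In isotropic coordinates the unit vectors of $\C^2$ are $(z,z^{-1})$. Normalize the four vectors, and represent each by its coordinate $z$. Positivity of the even facets says that $|v_1|=|v_2|$ and $|w_1|=|w_2|$. The odd facets are Lorentzian, which says that $v_2/w_1$ and $w_2/v_1$ are real. Up to an overall sign,
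\begin{equation}\label{two}
R^+(\Sigma)=\arg(v_2/v_1)+\arg(w_2/w_1)\in\pi\Z.
\end{equation}

Write $R_\lambda=R^+(c_\lambda\Sigma)$. We claim that the volume of $R_\lambda$ is constant for $0\le\lambda\le1$. For $n=2$ this follows from (\ref{two}) and continuity. For $n\ge3$ we use Schl\"afli's formula. It says that the differential of the volume of a simplex is a fixed multiple of $\sum\operatorname{vol}(\sigma)\,d\theta_\sigma$, summed over the faces of codimension two, where $\theta_\sigma$ is the dihedral angle. In $R_\lambda$ the signed sum of the dihedral angles at a face $\phi$ is $\pm R^+((c_\lambda\Sigma)/\phi)$. This is constant by (\ref{two}), and the claim follows.

Now we show by induction on $n$ that $K(R^+(\Sigma))=0$ for every positive or flat cross. This is known for $n=1$ by (\ref{odd}), and for flat crosses by the first paragraph. In general (\ref{K}), (\ref{dehn+}) and the inductive hypothesis give
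$$
K(R_\lambda)=\mathcal U(R_\lambda)\otimes1-1\otimes\mathcal U(R_\lambda).
$$
Hence $K(R_1)=K(R_0)=0$.

By (\ref{dehn+}), every numerical invariant except the volume now vanishes on $R_\lambda$. The volume vanishes on $R_1-R_0$.
\end{proof}

\subsection{The hyperbolic half}

Let $n$ be even, and let $x$ be an odd facet of a positive cross. Every proper subsequence of $x$ spans a positive subspace. So in the hyperbolic space of the span of $x$ the hyperplanes $x_i^\perp$ bound a compact simplex $P(x)$. Choose signs $\eta_i$ so that the vectors $\eta_ix_i$ point inward, and put
$$
\eta(x)=\sgn\bigl(\det x/\sqrt{-1}\bigr)\,\eta_1\cdots\eta_n.
$$
Because $n$ is even, this does not depend on the choice of a sheet of the hyperboloid. Put
$$
R^-(\Sigma)=\sum_{|S|\text{ odd}}\eta(x^S)\,P(x^S)\in\hat H_n.
$$

\begin{prop}\label{hyp}
$R^-(\Sigma)$ belongs to $N'_n$.
\end{prop}

\begin{proof}
For $n=2$, in the notation of (\ref{two}), the signed length is
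$$
\pm(\log|v_2/w_1|+\log|w_2/v_1|)=0.
$$
Let $n\ge4$ and argue by induction. A subsequence $\phi$ of $x$ with $a$ vertices determines a face of $P(x)$ of codimension $a$. In $\bar L_a$ the normal cone of this face is $\langle\phi^*\rangle\prod_{x_i\in\phi}\eta_i$, where $\phi^*$ is the basis of the span of $\phi$ dual to $\phi$. For even $a>0$ it follows that
\begin{equation}\label{dehn-}
\Delta_aR^-(\Sigma)=\sum_\phi\pm\langle\phi^*\rangle\otimes R^-(\Sigma/\phi),
\end{equation}
where $\phi$ runs through the faces with $a$ vertices. Since $K$ vanishes in odd degrees, every numerical invariant except the volume vanishes on $R^-(\Sigma)$.

Collect the terms of Schl\"afli's formula for $R^-(c_\lambda\Sigma)$ in the same way, with $a=2$. The differential of the angle of $\phi^*$ is multiplied by the volume of $R^-((c_\lambda\Sigma)/\phi)$, which is zero. So the volume is constant for $0<\lambda\le1$.

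As $\lambda\to0$, the Gram determinant $g$ of an odd facet tends to zero, while its proper principal minors have positive limits. The edge lengths of $P(x)$ satisfy $\sinh^2\ell_{ij}=-g\,g_{ij}/(g_ig_j)$, where subscripts denote omitted indices. So the simplices shrink to points, and the constant is zero.
\end{proof}

\section{The positive part of a building}

Let $n\ge4$. Let $\mathcal Y$ be the poset consisting of the nonzero positive subspaces and the Lorentzian subspaces of $\C^n$. The spans of the faces of a positive cross form an $(n-1)$-sphere in $\mathcal Y$. This section is devoted to the following statement.

\begin{prop}\label{Y}
The reduced homology of $\mathcal Y$ vanishes below degree $n-1$, and $H_{n-1}(\mathcal Y)$ is generated by positive crosses.
\end{prop}

\subsection{Chambers}

Consider the building of type $D_n$ belonging to $b$ \cite{AB}. A chamber $C$ is given by a flag $C_1\subset\dots\subset C_{n-1}$ of isotropic subspaces. Its vertices are $C_1,\dots,C_{n-2}$ and the two maximal isotropic subspaces $C^+$ and $C^-$ that contain $C_{n-1}$. Here $C^+$ is the one in the same family as $\R^n$. The apartments are given by crosses.

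Call $C$ \emph{positive} if $C^+$ is positive. By \S\ref{real}, $\mathcal Y$ is a subdivision of the union of the positive chambers, and for the rest of this section we identify the two. The apartments contained in $\mathcal Y$ are those of the positive crosses.

Recall from the proof of the Solomon--Tits theorem that a union of apartments containing a common chamber $C$ becomes contractible when the open chambers opposite to $C$ are removed. Such a union therefore has no reduced homology below degree $n-1$, and its top homology is generated by the given apartments.

Let $X=O_n(\C)/O(n)$ be the space of positive $n$-dimensional subspaces. It is a simply connected symmetric space of nonpositive curvature. We say that a positive chamber $C$ \emph{lies at} the point $C^+\in X$.

\begin{lemma}\label{cone}
Given $q$ and $r>0$, there is an $r'>0$ with the following property. If $q$ positive chambers lie within distance $r'$ of a point $x\in X$, then they are contained in $q$ apartments that have a chamber in common, and all chambers of these apartments are positive and lie within distance $r$ of $x$.
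\end{lemma}

\begin{proof}
We may take $x=\R^n$. Suppose first that $D$ is a chamber with $D^+=\R^n$. Let $C$ vary among the chambers opposite to $D$. Each vertex of type $+$ in the apartment through $C$ and $D$ then sweeps out a Schubert cell relative to $D$. The closure of that cell contains $D^+$. So for $C$ in a nonempty Zariski open set, all of these vertices are graphs.

Given $q$ such chambers $D$, we can choose one $C$ that serves for all. It also serves for all nearby $q$-tuples of chambers, with a uniform bound on the matrices $B$ that occur. The set of $q$-tuples of chambers lying at $\R^n$ is compact. Hence there are $\delta>0$ and $M$ such that any $q$ chambers with $\|B\|<\delta$ lie in apartments through a common chamber in which $\|B\|<M$ throughout.

Applying $c_\lambda$, which is an automorphism of the building, we may replace $\delta$ and $M$ by $\lambda\delta$ and $\lambda M$. Take $\lambda$ small.
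\end{proof}

\subsection{Proof of Proposition \ref{Y}}

For a simplex $\sigma$ of $\mathcal Y$, possibly empty, let $X_\sigma\subset X$ be the set of points at which the positive chambers containing $\sigma$ lie. This set is closed and convex. To see this, note that $O_n(\C)$ is transitive on positive chambers, so that we may take $\sigma$ in the standard chamber. Then $X_\sigma$ is the orbit of $\R^n$ under the stabilizer of $\sigma$. The stabilizer is a real algebraic group preserved by complex conjugation, which is the Cartan involution. So the orbit is a complete totally geodesic submanifold.

Fix $\varepsilon>0$. Let $\mathcal D(\sigma)$ be the simplicial complex whose simplices are the finite sets of positive chambers that contain $\sigma$ and lie in a common open ball of radius $\varepsilon$. Nearest-point projection allows us to take the center of the ball in $X_\sigma$. Thus $\mathcal D(\sigma)$ is the nerve of a convex open cover of $X_\sigma$, and it is contractible. Put $\mathcal D=\mathcal D(\emptyset)$, and let $\mathcal D'$ be the union of the $\mathcal D(\sigma)$ for $\sigma\ne\emptyset$.

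We use acyclic carriers to make two chain maps
$$
C_*(\operatorname{sd}\mathcal Y)\xrightarrow{\psi}C_*(\mathcal D')\xrightarrow{\theta}C_*(\mathcal Y).
$$
The map $\psi$ carries a simplex $\sigma_0<\dots<\sigma_k$ of the barycentric subdivision into $\mathcal D(\sigma_0)$. The map $\theta$ carries a set of chambers with a common vertex into their union, which is a cone. The composite is carried by the closed star of $\sigma_0$, as is the usual subdivision equivalence. So $\theta\psi$ is an isomorphism on homology, and $\theta$ is surjective on homology.

For small $\varepsilon$ we can extend $\theta$ over the $k$-skeleton of $\mathcal D$, for $k\le n-1$, with the following control. The image of a $k$-simplex is carried by at most $q_k$ chambers, all lying within distance $r_k$ of the chambers of the simplex. Here $q_k$ is independent of $\varepsilon$, and $r_k\to0$ as $\varepsilon\to0$. Indeed, simplices of $\mathcal D'$ satisfy this already. For any other $k$-simplex $\tau$, apply Lemma \ref{cone} to the chambers that carry $\theta(\partial\tau)$, and fill this cycle in the resulting union of apartments. When $\tau$ is an $n$-simplex, the same step shows that $\theta(\partial\tau)$ is an integer combination of positive crosses.

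Every reduced cycle in $\mathcal D'$ bounds in $\mathcal D$. Its image under $\theta$ is therefore a boundary if its degree is less than $n-1$, and a combination of positive crosses if its degree is $n-1$. \qed

\section{Orthogonal groups of rational function fields}

Let $O_n(F)$ be the orthogonal group of the sum of $n$ squares. In this section and the next we prove:

\begin{thm}\label{vanish}
For every odd prime $p$, $h_i(O_n(\C))=0$ for $i<n$.
\end{thm}

All fields will be subfields of $\C$ containing $\bar\Q$. If $n$ is odd then $h_*(O_n(F))=0$, because the central element $-1$ has determinant $-1$. Since $O_2(F)=F^*\rtimes\Z/2$, we have
\begin{equation}\label{O2}
h_0(O_2(F))=0,\qquad h_1(O_2(F))=F^*\otimes\F.
\end{equation}
This proves the theorem for $n=2$. \emph{Until the end of \S5 we fix an even $n\ge4$ and assume the theorem for all smaller values.}

If $k$ is algebraically closed, then $h_*(O_a(k))\to h_*(O_a(\C))$ is injective. Indeed, a null-homology is defined over a finitely generated $k$-algebra, and that algebra maps to $k$. So vanishing statements over $\C$ also hold over $k$.

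\subsection{The critical group}

Put $\mathsf E=h_{n-1}(O_n(\C))$ and $\Gamma=\Aut(\C/\bar\Q)$.

\begin{lemma}\label{critical}
We have $h_i(O_n(\C))=0$ for $i<n-1$. If $\Gamma$ acts trivially on $\mathsf E$, then $\mathsf E=0$.
\end{lemma}

\begin{proof}
Consider the complex of those tuples of nonzero vectors in $\C^n$ all of whose subtuples span nondegenerate subspaces. It is acyclic, since a generic vector can be adjoined to any finite set of such tuples. Filter it by the dimension of the span. The $a$th quotient is the sum, over nondegenerate subspaces $W$ of dimension $a$, of a complex $C(W)$ that begins in degree $a-1$. Put
$$
P_a=h_0(O_a(\C);H_{a-1}C(\C^a)).
$$
Suppose that $P_a=0$ for $0<a<n$. The stabilizer of $W$ is $O_a\times O_{n-a}$, so by the K\"unneth formula the $a$th quotient contributes nothing below degree $a+(n-a)=n$. Therefore $h_i(O_n(\C))=0$ for $i<n-1$, and $\mathsf E=P_n$. Applying the same argument successively in the smaller dimensions gives $P_a=h_{a-1}(O_a(\C))=0$, which justifies the supposition.

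The group $P_n$ is generated by classes of bases. Subdivide a basis barycentrically, using a generic vector in the span of each face. This is a sequence of stellar subdivisions, and each of them is a relation in $P_n$. Each resulting basis is a generic basis adapted to a flag of nondegenerate subspaces, so the entries of its symmetric Gram matrix are algebraically independent.

For such a basis $x$, the determinant of the Gram matrix is not a square in the field generated by its entries. So some $\gamma\in\Gamma$ fixes the Gram matrix and negates $\det x$. Then $\gamma x$ is the image of $x$ under an isometry of determinant $-1$, and $\gamma$ negates the class of $x$. If $\Gamma$ acts trivially, this class is zero.
\end{proof}

For the rest of this section $k$ is a countable algebraically closed field and $F=k(u)$, with $u$ transcendental.

\begin{prop}\label{rational}
Let $2\le l\le n$. Then $h_i(O_l(F))=0$ for $i<l-1$, and $h_{l-1}(O_l(F))$ is generated by the images of
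$$
h_{l-1}(O_l(k))\qquad\text{and}\qquad h_{l-2}(O_{l-2}(k))\otimes h_1(O_2(F)).
$$
\end{prop}

We may assume that $l$ is even and at least $4$. Put $V=F^l$ and $G=O_l(F)$. The plan is to represent every cycle of degree less than $l$ by vectors whose inner products are constant.

\subsection{Lattices}

A \emph{lattice} is a vector bundle $\mathcal E$ on $\mathbb P^1_k$ with generic fiber $V$, on which the bilinear form is regular. Thus $\mathcal E$ is contained in its dual $\mathcal E^\vee$. Put
$$
\delta(\mathcal E)=-\deg\mathcal E,\qquad a(\mathcal E)=\dim H^0(\mathcal E(-1)).
$$
The length of $\mathcal E^\vee/\mathcal E$ is $2\delta$. By Riemann--Roch,
\begin{equation}\label{RR}
\dim H^0(\mathcal E)\ge l-\delta,\qquad \dim H^0(\mathcal E^\vee(-1))=a+\delta.
\end{equation}
Let $\mathcal L_j$ be the poset of lattices with $\delta\le j$.

\begin{lemma}\label{lattices}
The reduced homology of $\mathcal L_j$ vanishes below degree $j$.
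\end{lemma}

\begin{proof}
The poset of all lattices is closed under intersection, so it is contractible. Build it up in order of increasing $\delta$. It suffices to show that the poset of lattices strictly containing $\mathcal E$ has reduced homology at most in degree $\delta(\mathcal E)-1$.

That poset consists of the nonzero submodules of $D=\mathcal E^\vee/\mathcal E$ that are isotropic for the linking form. Taking socles retracts it to the join, over the points $z$ of the support of $D$, of the posets of nonzero isotropic subspaces of the socle of $D_z$.

If some $D_z$ is not semisimple, then the form on its socle has a nonzero radical, and the join is contractible. Otherwise each $D_z$ is a nondegenerate quadratic space over $k$. Its dimension is an even number $2r_z$, because the discriminant of $V$ is a square. Its poset of isotropic subspaces is a wedge of $(r_z-1)$-spheres. Finally $\sum r_z=\delta$.
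\end{proof}

Call $\mathcal E$ \emph{good} if $a=0$, or if $a=1$ and $\delta=0$. Let $\mathcal G_j\subset\mathcal L_j$ be the poset of good lattices.

\begin{lemma}\label{good}
The map $h_i(G;\mathcal G_{l-1})\to h_i(G)$ is surjective for $i<l$.
\end{lemma}

\begin{proof}
We show that every reduced $j$-cycle $y$ in $\mathcal G_j$ bounds in $\mathcal G_{j+1}$. This allows us to construct, degree by degree, an equivariant augmented chain map from the $(l-1)$-skeleton of a free resolution of $\Z$ to $C_*(\mathcal G_{l-1})$. The lemma follows from that.

By Lemma \ref{lattices}, $y=\partial c$ for a chain $c$ in $\mathcal L_{j+1}$. Choose a point $z$ at which the finitely many lattices occurring in $c$ all have the same self-dual stalk. Let $\ell$ be an isotropic line in their common fiber at $z$. For each of these lattices $\mathcal E$, let $\mathcal E^-$ consist of the sections whose value at $z$ is orthogonal to $\ell$. At $z$ the module $(\mathcal E^-)^\vee/\mathcal E^-$ is a hyperbolic plane. One of its two isotropic lines gives $\mathcal E$, and the other gives a new lattice $\mathcal E'$. So we have order-preserving operations
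$$
\mathcal E\supset\mathcal E^-\subset\mathcal E',\qquad \delta(\mathcal E^-)=\delta(\mathcal E)+1,\qquad\delta(\mathcal E')=\delta(\mathcal E).
$$

A bundle on $\mathbb P^1$ that has a nonzero section has one that does not vanish at $z$. The quadric of isotropic lines is irreducible and lies in no hyperplane. We can therefore choose $\ell$ so that each nonzero space $H^0(\mathcal E(-1))$ or $H^0(\mathcal E^\vee(-1))$ contains a section whose value at $z$ is not orthogonal to $\ell$. Then
$$
a(\mathcal E^-)=\max(a(\mathcal E)-1,0).
$$
If $a(\mathcal E)+\delta(\mathcal E)>0$, the chosen section of $\mathcal E^\vee(-1)$ belongs to $(\mathcal E^-)^\vee(-1)$ but not to its subsheaf $\mathcal E'^\vee(-1)$. By (\ref{RR}) this gives $a(\mathcal E')\le a(\mathcal E^-)$. If $a(\mathcal E)=\delta(\mathcal E)=0$, then $a(\mathcal E')\le1$.

Thus if $\mathcal E$ is good, so are $\mathcal E^-$ and $\mathcal E'$. If $\mathcal E$ is not good, then $a(\mathcal E')<a(\mathcal E)$. It follows that $y$ is homologous to $y'=\partial c'$ in $\mathcal G_{j+1}$. After finitely many repetitions, all the lattices of the filling are good.
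\end{proof}

\subsection{Constant subspaces}

Call a $k$-subspace $W\subset V$ \emph{constant} if the form takes values in $k$ on $W$ and the map $W\otimes_kF\to V$ is injective. Let $\mathcal C$ be the poset of nonzero constant subspaces. Let $\mathcal C'\subset\mathcal C$ consist of the nondegenerate ones.

\begin{lemma}\label{constant}
The map $h_i(G;\mathcal C')\to h_i(G)$ is surjective for $i<l$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{compare} twice, first to pass from $\mathcal G_{l-1}$ to $\mathcal C$. To a chain of lattices with smallest member $\mathcal E$, assign the poset of nonzero constant subspaces of $H^0(\mathcal E)$.

If $a(\mathcal E)=0$, then $\mathcal E$ has no summand of positive degree. So $H^0(\mathcal E)$ is itself constant, and it is nonzero by (\ref{RR}). The poset has a maximum, and we take $U=1$.

Otherwise $\mathcal E$ is self-dual, the chain consists of $\mathcal E$ alone, and
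$$
\mathcal E\cong\mathcal O(1)\oplus\mathcal O^{l-2}\oplus\mathcal O(-1).
$$
The radical of the form on $H=H^0(\mathcal E)$ is the plane $\Pi=H^0(\mathcal O(1))$. A subspace of $H$ is constant if and only if it does not contain $\Pi$. For $\pi\in\Pi$ and $w\in H$, the Eichler transformation
$$
x\mapsto x+(x\cdot w)\pi-(x\cdot\pi)w-\tfrac12(w\cdot w)(x\cdot\pi)\pi
$$
preserves $\mathcal E$. These transformations generate a normal subgroup $U\cong\operatorname{Hom}_k(H/\Pi,\Pi)$ of the stabilizer of $\mathcal E$. The $U$-orbit of a flag of subspaces $W\subset H$ is determined by the pairs $(W\cap\Pi,\ \text{image of $W$ in }H/\Pi)$, and the stabilizer of the flag is a $k$-subspace of $U$. So the orbit space is the poset of pairs $(A,B)\ne(0,0)$ with $A\subsetneq\Pi$ and $B\subset H/\Pi$. It is contracted by $(A,B)\le(A,H/\Pi)\ge(0,H/\Pi)$.

Next we pass from $\mathcal C$ to $\mathcal C'$. To a chain with largest member $W$, assign the poset of those $M\in\mathcal C'$ that contain $W$. Let $I$ be the radical of $W$. Let $U$ be the unipotent group of isometries that fix $W$ pointwise and act trivially on $W^\perp/FI$. Splitting off a complement of $I$ in $W$, we may assume that $W=I$.

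Each $M$ gives a nondegenerate constant subspace $\bar M=(M\cap I^\perp)/I$ of $I^\perp/FI$, possibly zero. A chain $M_0\subset\dots\subset M_q$ can be recovered from the chain of the $\bar M_i$ together with an isotropic subspace $I^*\subset M_0$ dual to $I$. The group $U$ acts simply transitively on the isotropic $k$-subspaces of $V$ dual to $I$. So the orbit space is the poset of all $\bar M$, which has the minimum $0$. The stabilizer of the chain is the unipotent radical of the stabilizer of $I$ in $O(M_0)$, which is rational.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
Use induction on $l$, starting with (\ref{O2}). By Witt's theorem, the stabilizer of a $q$-simplex of $\mathcal C'$ is conjugate to
$$
O_{a_0}(k)\times\dots\times O_{a_q}(k)\times O_c(F),\qquad a_0+\dots+a_q+c=l,\quad a_i>0.
$$
If $c>0$, the simplex contributes to $h_*(G;\mathcal C')$ only in degrees at least $q+l-1$. If $c=0$ and $q>0$, it contributes only in degrees at least $q+l$. If $c=q=0$, it contributes $h_*(O_l(k))$, which vanishes below degree $l-1$ by Lemma \ref{critical} and our standing assumption.

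So there is no homology below degree $l-1$. In that degree the homology is generated by $h_{l-1}(O_l(k))$ and the groups $h_{l-c}(O_{l-c}(k))\otimes h_{c-1}(O_c(F))$ with $0<c<l$. Now apply Lemma \ref{constant} and the inductive hypothesis for $c$.
\end{proof}

\section{The complex orthogonal group}

We complete the proof of Theorem \ref{vanish} by showing that $\Gamma$ acts trivially on $\mathsf E$. First we show that certain one-parameter families of elements of $\mathsf E$ are constant. Then we show that there are enough such families.

\subsection{Indecomposables}

Let $\Dec(F)$ be the poset of decompositions of $F^n$ into two or more mutually orthogonal nonzero split subspaces of even dimension, ordered by refinement. We call the summands \emph{blocks}. Adjoining the trivial decomposition gives the cone $\Dec^+(F)$. Put
$$
Q(F)=h_{n-1}(O_n(F);\Dec^+(F),\Dec(F)).
$$

\begin{lemma}\label{Q}
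The natural map $\mathsf E\to Q(\C)$ is an isomorphism. If $k$ is countable and algebraically closed, then the image of $Q(k(u))$ in $\mathsf E$ is fixed pointwise by $\Aut(\C/k)$.
\end{lemma}

\begin{proof}
Filter $\Dec(F)$ by the number $r$ of blocks. The nontrivial proper coarsenings of a decomposition form the proper part of a partition lattice. This has reduced homology $\Lambda_r$ in degree $r-3$ only. The stabilizer of the decomposition has a normal subgroup $\prod O_{a_i}(F)$ of finite index, which acts trivially on $\Lambda_r$. For $F=\C$ the $r$th filtration quotient therefore contributes nothing below degree $r-2+n$. This gives the first statement.

Now let $F$ range over the poset of all rational function fields in one variable over $k$ inside $\C$. Call a functor from this poset to abelian groups \emph{negligible} if it has no nonzero map to a constant functor. Quotients and extensions of negligible functors are negligible. Every functor of the form
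$$
F\mapsto (F^*\otimes\F)\otimes M(F)
$$
is negligible. The reason is that $k(u)^*\otimes\F$ is generated by the elements $u-a$, and each of these dies in the rational function field $k((u-a)^{1/p})$.

By Proposition \ref{rational}, the $r$th filtration quotient contributes nothing below degree $r-2+\sum(a_i-1)=n-2$. In that degree it contributes a sum of quotients of the groups
$$
\Lambda_r\otimes\bigotimes_i h_{a_i-1}(O_{a_i}(F)).
$$
These are negligible, by the same proposition and (\ref{O2}). Since $n-2$ is the lowest degree that occurs, $h_{n-2}(O_n(F);\Dec(F))$ is an iterated extension of their quotients. So it is negligible.

As $h_{n-2}(O_n(F))=0$, we have an exact sequence
$$
h_{n-1}(O_n(F))\to Q(F)\to h_{n-2}(O_n(F);\Dec(F))\to0.
$$
Modulo the image of $h_{n-1}(O_n(k))$, the first term is negligible too. Hence the map from $Q(F)$ to the constant functor $\mathsf E/h_{n-1}(O_n(k))$ is zero.
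\end{proof}

\subsection{The double Steinberg module}

Put $\mathcal M_j(F)=\St(F^j)\otimes\St(F^j)\otimes\F$, and
$$
A_j(F)=H_0(GL_j(F);\mathcal M_j(F)),\qquad B_j(F)=H_1(GL_j(F);\mathcal M_j(F)).
$$
Theorem C of \cite{GKR} says that the pairing in which complete flags are orthonormal induces an isomorphism $(\St(F^j)\otimes\St(F^j))_{GL_j(F)}\cong\Z$. Thus $A_j(F)=\F$, compatibly with field extensions.

\begin{lemma}\label{generic}
Let $\theta:B_j(\C)\to\mathsf E$ be $\Gamma$-equivariant. Suppose that for every countable algebraically closed $k$ and every $u\notin k$, the image of $B_j(k(u))$ is fixed pointwise by $\Aut(\C/k)$. Then $\theta=0$.
\end{lemma}

\begin{proof}
Use induction on $j$, the case $j=0$ being trivial. Let $G_j\subset GL_j(F)$ be the stabilizer of a nonzero vector. As a $G_j$-module, $\St(F^j)$ is induced from the $GL_{j-1}(F)$-module $\St(F^{j-1})$ \cite{Re}. So as a $GL_{j-1}(F)$-module it is $\St(F^{j-1})\otimes\Z[(F^{j-1})^*]$. For $j\ge2$, Shapiro's lemma and duality now give
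$$
H_*(G_j;\mathcal M_j)\cong H_*(GL_{j-1};\mathcal M_{j-1})\oplus H_*(G_{j-1};\mathcal M_{j-1}).
$$
Therefore, naturally in $F$,
$$
H_0(G_j;\mathcal M_j)=\bigoplus_{0\le i<j}A_i,\qquad H_1(G_j;\mathcal M_j)=\bigoplus_{0\le i<j}B_i.
$$

Tensor $\mathcal M_j(F)$ with the complex of tuples of nonzero vectors in $F^j$, and let $D_\bullet(F)$ be the complex of coinvariants. There is an exact sequence
$$
H_1(G_j;\mathcal M_j)\to B_j(F)\to H_1(D_\bullet(F))\to0.
$$
By induction $\theta$ factors through $H_1(D_\bullet(\C))$.

Both $D_0(F)=\bigoplus_{i<j}A_i$ and $H_0(D_\bullet(F))=A_j$ are independent of $F$. Hence so is $\partial D_1(F)$. Choose a linear section $\sigma:\partial D_1\to D_1(\bar\Q)$, and extend $\theta$ to all of $D_1(\C)$ by $\theta(c)=\theta(c-\sigma\partial c)$. The extension is $\Gamma$-equivariant and kills boundaries. It takes $D_1(k(u))$ to elements fixed by $\Aut(\C/k)$.

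Let $\mu\in\mathcal M_j(\C)$ and $v\ne0$ be defined over a countable field $k_0$. Let $y$ be a vector whose coordinates are algebraically independent over $k_0$. Let $k$ be the algebraic closure of the field generated over $k_0$ by all the coordinates but one. The chain $\mu\otimes(v,y)$ is defined over a rational function field over $k$. So $\theta(\mu\otimes(v,y))$ does not change when the remaining coordinate is replaced by any other number transcendental over $k$.

Any two generic vectors are connected by such replacements, by way of a third vector independent of both. Thus $\theta(\mu\otimes(v,y))$ has the same value $\alpha(\mu\otimes v)$ for all sufficiently generic $y$. This value is linear in $\mu$ and invariant under $GL_j(\C)$, so $\alpha$ is a map on $D_0(\C)$. Taking the boundary of $\mu\otimes(v,w,y)$, we find
$$
\theta(\mu\otimes(v,w))=\alpha(\mu\otimes v)-\alpha(\mu\otimes w).
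$$
Hence $\theta$ vanishes on cycles.
\end{proof}

\subsection{Pairs of flags}

Write $n=2m$, $V=F^n$ and $G=O_n(F)$. The poset $\mathcal I$ of nonzero isotropic subspaces of $V$ is a wedge of $(m-1)$-spheres. So the join $\mathcal I*\mathcal I$ is $(n-2)$-connected.

A \emph{grading} is a decomposition $V=\bigoplus_{\lambda\in\R^2}V_\lambda$ such that $V_0\ne V$, and $V_\lambda\perp V_\mu$ unless $\lambda+\mu=0$. For $j=1,2$, the nonzero spaces $\sum_{\lambda_j\ge c}V_\lambda$ with $c>0$ form an isotropic flag. So a grading determines a simplex of $\mathcal I*\mathcal I$, and we call its collection of summands a \emph{splitting} of that simplex.

Every simplex has a splitting, because two isotropic flags have a common hyperbolic basis. The stabilizer of the simplex is the semidirect product of the stabilizer of a splitting and a unipotent group that permutes the splittings transitively. A splitting of a simplex gives splittings of its faces, by letting values of $|\lambda_j|$ coalesce with each other or with $0$.

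The split simplices thus form a regular cell complex. Let $\mathcal X$ be its poset of cells. The map to $\mathcal I*\mathcal I$ is a bijection on orbits of cells and a homology isomorphism on stabilizers. Consequently
\begin{equation}\label{onto}
h_{n-1}(G;\mathcal X)\to h_{n-1}(G)\quad\text{is surjective.}
\end{equation}

The nonzero spaces $V_\lambda+V_{-\lambda}$ form an element of $\Dec^+(F)$. This defines an equivariant poset map $\mathcal X\to\Dec^+(F)$. Let $\mathcal X'$ be the preimage of $\Dec(F)$, and put
$$
Z(F)=h_{n-1}(G;\mathcal X,\mathcal X').
$$
We obtain a natural map $Z(F)\to Q(F)$. For $F=\C$ it is surjective, by (\ref{onto}) and Lemma \ref{Q}.

\begin{lemma}\label{Z}
There is an exact sequence, natural in $F$,
$$
B_m(F)^2\to Z(F)\to A_m(F)^2\to A_m(F)^2.
$$
\end{lemma}

\begin{proof}
The cells outside $\mathcal X'$ are those with $V=E\oplus E^*$, where $E=V_\lambda$ and $E^*=V_{-\lambda}$. There are two orbits of edges, with $\lambda=(1,\pm1)$, and two orbits of vertices, with $\lambda=(1,0)$ or $(0,1)$. Each has stabilizer $GL(E)$, on which the determinant of $V$ is trivial. Adjoin to $\mathcal X'$ first the edges and then the vertices. Each is attached by a cone on the poset of cells strictly above it.

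The cells above an edge are the split simplices of $\mathcal T(E)*\mathcal T(E)$. As before, forgetting the splittings does not change equivariant homology. The join has reduced homology $\St(E)\otimes\St(E)$ in degree $n-3$. So each orbit of edges contributes $H_{i-n+2}(GL_m(F);\mathcal M_m)$ in degree $i$.

The cells above a vertex are the split simplices of $\mathcal T(E)*\mathcal J$. Here $\mathcal J$ is the poset of nonzero isotropic subspaces of the form $P\oplus P'$, with $P\subset E$ and $P'\subset E^*$. It is the union of the two contractible subposets defined by $P\ne0$ and by $P'\ne0$. Their intersection is the poset of intervals of $\mathcal T(E)$. So $\mathcal J$ is equivalent to the suspension of $\mathcal T(E)$, and each orbit of vertices contributes $H_{i-n+1}(GL_m(F);\mathcal M_m)$ in degree $i$.

The stated sequence is part of the exact sequence of this two-step filtration.
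\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
The group $A_m(F)$ is independent of $F$. By Lemma \ref{Z}, $Z(\C)$ is therefore generated by the images of $Z(\bar\Q)$ and of two copies of $B_m(\C)$. By Lemma \ref{Q}, each of the two composites
$$
B_m(\C)\to Z(\C)\to Q(\C)=\mathsf E
$$
satisfies the hypothesis of Lemma \ref{generic}. So both are zero, and $\mathsf E$ is the image of $Z(\bar\Q)$. Thus $\Gamma$ acts trivially on $\mathsf E$, and Lemma \ref{critical} completes the induction.
\end{proof}

\section{Divisibility}

We return to real polytopes, and combine Proposition \ref{Y} with Theorem \ref{vanish}.

\subsection{The groups modulo an odd prime}

\begin{thm}\label{span}
Let $n\ge4$ be even and let $p$ be an odd prime. Then $\bar L_n\otimes\F$ is spanned by the classes $R^+(\Sigma)$, and $\hat H_n\otimes\F$ is spanned by the classes $R^-(\Sigma)$, as $\Sigma$ runs through the positive crosses in $\C^n$.
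\end{thm}

\begin{proof}
Put $G=O_n(\C)$, and filter the poset $\mathcal Y$ by dimension. The poset below a positive subspace $W$ is $\mathcal T(W)$. Orthogonal complements identify the poset below a Lorentzian subspace with the poset of proper geodesic subspaces of its hyperbolic space. By \S\ref{st}, the reduced homology of $\mathcal Y$ is therefore computed, with a shift by one, by a complex
$$
C_n\to C_{n-1}\to\dots\to C_0=\Z.
$$
For $a<n$, $C_a$ is the sum of $\St(W)$ over the positive subspaces of dimension $a$. The term $C_n$ has in addition a copy of $\St(H^{n-1})$ for each Lorentzian subspace.

Let $Z_a$ be the group of cycles in $C_a$. By Proposition \ref{Y} the sequences
$$
0\to Z_a\to C_a\to Z_{a-1}\to0
$$
are exact for $1\le a\le n$. By the same proposition, $Z_n$ is generated by the elements $\sum_S(-1)^{|S|}[x^S]$ belonging to positive crosses.

For $a<n$ the module $C_a$ is induced from $O(a)\times O_{n-a}(\C)$, with the second factor acting trivially. By Theorem \ref{vanish} and the K\"unneth formula, $h_i(G;C_a)=0$ for $i<n-a$. Induction on $a$, starting with $Z_0=C_0$, gives $h_i(G;Z_a)=0$ in the same range. In particular $h_0(G;Z_{n-1})=0$, so that $Z_n$ generates $h_0(G;C_n)$.

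The stabilizer of a Lorentzian subspace is $\{\pm1\}\times\operatorname{Isom}H^{n-1}$, and $-1$ has determinant $1$. So by (\ref{coinv}),
$$
h_0(G;C_n)=(\bar L_n\oplus\hat H_n)\otimes\F.
$$
The element belonging to $\Sigma$ goes to $(R^+(\Sigma),\pm R^-(\Sigma))$.
\end{proof}

\begin{thm}\label{main}
For every $n\ge2$ the group $\hat L_n/N_n$ is a rational vector space. For every even $n\ge2$, so is $\hat H_n/N'_n$.
\end{thm}

\begin{proof}
These groups are torsion-free and $2$-divisible, and for $n=2$ both are $\R$. Let $p$ be an odd prime and let $n\ge3$. The hyperbolic case follows from Theorem \ref{span} and Proposition \ref{hyp}. In the spherical case we have
$$
\hat L_n=p\hat L_n+N_n+s\hat L_{n-1}.
$$
This holds by (\ref{odd}) if $n$ is odd, and by Theorem \ref{span} and Proposition \ref{sph} if $n$ is even. Since $sN_{n-1}\subset N_n$, induction on $n$ removes the last term.
\end{proof}

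The next result uses the Dehn invariants $\Delta_a$ themselves. Its hypothesis is a positive answer to the generalized third problem of Hilbert.

\begin{cor}\label{hilbert}
Suppose that for each even $j$ with $2\le j\le n$, the volume and the maps $\Delta_a$ with $0<a<j$ separate the elements of $\hat L_j$. Then $\hat L_j$ is divisible for $2\le j\le n$. Under the corresponding hypothesis on the groups $\hat H_j$, they are divisible for even $j\le n$.
\end{cor}

\begin{proof}
We show by induction on $j\ge 2$ that $R^+(\Sigma)$ vanishes in $\bar L_j$. For $j=2$ this is (\ref{two}). For odd $j\ge3$ the group $\bar L_j$ is zero, being $2$-divisible and killed by $2$.

Let $j\ge4$ be even. The group $\bar L_1\otimes\hat L_{j-1}$ is zero for the same reason. So (\ref{dehn+}) shows that $R^+(\Sigma)-R^+(c_0\Sigma)$ is killed by $\Delta_a$ for $0<a<j$. Its volume is zero by Proposition \ref{sph}, so it is zero. Hence $R^+(\Sigma)$ vanishes in $\bar L_j$. The proof of Theorem \ref{main} now goes through without the term $N_n$.

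In the hyperbolic case, (\ref{dehn-}) and Proposition \ref{hyp} give $R^-(\Sigma)=0$ by the same induction.
\end{proof}

\subsection{Mixed dimensions}

We use the $\star$-product of \cite[\S3]{Go}. Recall from \cite[\S7.2]{Go} that for $n\ge1$ the integer-valued invariants $\epsilon=T^{1,1}$ and $e=T^{1,-1}$ map $t^{n-1}L_1\subset L_n$ isomorphically to $\Z^2$.

\begin{thm}\label{mixed}
For $n\ge1$, the quotient of $L_n$ by the common kernel of all the invariants $T^{x_0,\dots,x_r}$ is the direct sum of $\Z^2$ and a rational vector space.
\end{thm}

\begin{proof}
Put $D=\hat L/N$, and let $\tau:L\to D$ be the projection. The product $(\mathcal W\otimes1)\star(1\otimes\tau)$ has components
$$
\alpha_j:L_n\to\R\otimes D_{n-j},\qquad \alpha_j(P)=\sum_{\dim\sigma=n-j}\mathcal W(\nu(\sigma,P))\otimes\tau(\sigma).
$$
Each $T^{x_0,\dots,x_r}$ factors through $\alpha=(\alpha_j)$, since it is the $\star$-product of a scaling of $\mathcal W$ with $T^{0,x_1,\dots,x_r}$.

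Suppose that $\alpha_i(\xi)=0$ for $i<j$. From $1\otimes\mathcal W=(\mathcal W\otimes1)\star K$ and associativity we get
$$
(1\otimes\mathcal W)\star\tau=(\mathcal W\otimes1)\star(K\star\tau),
$$
with values in $\R\otimes\R\otimes D$. By the definition of $N$, the map $K\star\tau$ factors through $D$. Evaluate both sides on $\xi$ and take the component in $D_{n-j}$. The result says that $\alpha_j(\xi)$ has the same image under the two inclusions of $\R$ in $\R\otimes\R$. Hence $\alpha_j(\xi)\in\Q\otimes D_{n-j}$.

Filter $\alpha(L_n)$ by the vanishing of $\alpha_0,\dots,\alpha_{j-1}$. The $j$th quotient is contained in $\Q\otimes D_{n-j}$. It contains $D_{n-j}$, which comes from $t^jL_{n-j}$. For $n-j\ge2$ these two groups are the same rational vector space, by Theorem \ref{main}. The remaining subgroup, defined by $\alpha_0=\dots=\alpha_{n-2}=0$, lies between $\alpha(t^{n-1}L_1)$ and its rational span. It equals $\alpha(t^{n-1}L_1)$, because $\epsilon$ and $e$ take integer values.

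So the kernel of the split surjection $(\epsilon,e):\alpha(L_n)\to\Z^2$ is divisible. Its image under the invariants $T^{x_0,\dots,x_r}$ is divisible and torsion-free.
\end{proof}

\subsection{What remains}

By Theorem \ref{span}, the spherical groups are divisible if and only if every $R^+(\Sigma)$ is divisible in $\bar L_n$ by every odd prime. A dissection showing that $R^+(\Sigma)=0$ in $\bar L_n$ would settle this. If on the other hand some $R^+(\Sigma)$ with $n\ge 2$ is nonzero in $\bar L_n$, then in the least such dimension $R^+(\Sigma)-R^+(c_0\Sigma)$ is a counterexample to the generalized third problem of Hilbert. The same alternative applies to $R^-(\Sigma)$. We have not been able to decide it in general.

\end{document}
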